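\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title[Discrete turbulence with Gibbs data]
{The limit of discrete turbulence for the three-dimensional cubic NLS equation with Gibbs data}
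\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the renormalized defocusing cubic NLS equation on $\T^3$ with coupling $\la$, frequency cutoff $N$ and initial data distributed by the Gibbs ($\Phi^4_3$) measure. We prove that when $\la\to0$ and $N\to\infty$, with no relation between the two, the solutions converge on time intervals of length $T/\la$, for any $T$, to a deterministic flow. It is the flow of the effective (resonant) equation of discrete turbulence on the Gaussian ensemble with the Rayleigh--Jeans spectrum, which we construct and show to be unique. In this problem every dyadic shell of frequencies is at the critical scaling, and the proof uses no expansion of the solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting}
The spectra predicted by the wave turbulence theory (WT) are power laws which extend to arbitrarily high wave numbers \cite{ZLF,Naz}. The simplest one is the Rayleigh--Jeans spectrum of thermal equilibrium. The rigorous works on the WT limits of the NLS equation, on the contrary, deal with fast decaying spectra or with lattice models. This is so, in particular, for the \emph{limit of discrete turbulence}, in which the nonlinearity goes to zero on a fixed torus and only the exact resonances survive \cite{KM,HKM}. The resulting effective equation is the starting point of the kinetic theory of Dymov, Kuksin, Maiocchi and Vl\u{a}du\c{t} \cite{DKMV} and Dymov \cite{Dy}. Our goal is to establish this limit for the thermal equilibrium in dimension three.

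Let $\T^3=\R^3/2\pi\Z^3$ carry the normalized Lebesgue measure. We write $u=\sum u_ke^{ik\cdot x}$ and $\|u\|^2=\sum|u_k|^2$. We fix $L\ge1$ and set
\[
\om_k=L^2+|k|^2,\qquad n_k=1/\om_k,\qquad k\in\Z^3 .
\]
Let $\mu$ be the law of the sequence $(\sqrt{n_k}\,g_k)$, where $g_k$ are independent standard complex Gaussian variables. This is the Rayleigh--Jeans ensemble, or the free field. For a dyadic $N$ let $\Pi_N$ be the projection to the modes $|k|_\infty\le N$. We consider the equation
\begin{equation}\label{NLS}
\partial_tu=i(L^2-\Delta)u+i\la\,\Pi_N\big((|u|^2-2\|u\|^2)u\big)+i\la^2c_Nu,\qquad u=\Pi_Nu,
\end{equation}
where $0<\la\le1$ and
\[
c_N=2\sum_{k_1+k_2=k_3,\ |k_i|_\infty\le N}n_{k_1}n_{k_2}n_{k_3}\asymp\ln N
\]
is the usual mass counterterm. The initial data are distributed by the Gibbs measure
\begin{equation}\label{Gibbs}
d\rho=d\rho_{\la,N}\propto e^{-V(u)}\,d(\Pi_N\mu),\qquad
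V(u)=\frac\la2\int\big(|u|^4-4\sigma_N|u|^2+2\sigma_N^2\big)dx+\la^2c_N\|u\|^2,
\end{equation}
where $\sigma_N=\sum_{|k|_\infty\le N}n_k$. Equation \eqref{NLS} is Hamiltonian and conserves $\|u\|$, so it preserves $\rho$. The measures \eqref{Gibbs} are the standard approximations of the complex $\Phi^4_3$ measure.

We pass to the slow time $\tau=\la t$ and to the interaction representation,
\begin{equation}\label{inter}
a^{\la,N}_k(\tau)=e^{-i\om_k\tau/\la}u_k(\tau/\la).
\end{equation}
If the oscillating terms are formally dropped, we get the \emph{effective equation}
\begin{equation}\label{eff}
\dot a_k=iY_k(a),\qquad Y_k(a)=\sum_{l,m,j}\chi(k,l,m,j)\,a_ma_j\bar a_l-|a_k|^2a_k .
\end{equation}
Here $\chi=1$ if $k+l=m+j$, $(m-k)\cdot(j-k)=0$ and $m,j\ne k$, and $\chi=0$ otherwise. So $\chi$ is the indicator of non-degenerate rectangles with the diagonals $kl$ and $mj$.

The substitution $s=k/L$, $\tilde a_s(\tau)=La_k(\varepsilon\tau)$ turns \eqref{eff} into the effective equation of \cite{Dy} on the torus of period $L$, without damping and forcing, and turns $n_k$ into $(1+|s|^2)^{-1}$. Thus the times $\tau\sim1$ in \eqref{eff} correspond to the \emph{critical} scaling $\varepsilon\sim1$. The same substitution with any $K\ge L$ in place of $L$ shows that every shell $|k|\sim K$ is critical too. In the terminology of \cite{DNY4}, the problem is probabilistically critical: the first Picard iterate is no smoother than the data.

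\subsection{Results}
The precise statements are given in Section~\ref{s:detail}. The first result gives a meaning to the limiting dynamics.

\medskip
\noindent{\bf Theorem A.} {\it For $\mu$-almost every initial condition the Galerkin approximations of \eqref{eff} converge for all times. The limit is a flow $\Phi_\tau$ which preserves $\mu$. Any random solution of \eqref{eff} which has the law $\mu$ at each time is given by this flow.}

\medskip
\noindent{\bf Main Theorem.} {\it Let $u$ solve \eqref{NLS} with the Gibbs initial data. When $\la\to0$ and $N\to\infty$ in an arbitrary way, the process \eqref{inter} converges in law, on every bounded interval of the slow time, to $\Phi_\tau a$, where $a$ has the law $\mu$. All multi-time moments converge as well.}

\medskip
In particular one may remove the cutoff first. So all Gibbs solutions of the cubic NLS equation on $\T^3$ which arise as limits of \eqref{NLS} become deterministic in the weak coupling limit, and follow the same flow during arbitrarily many nonlinear times. On these times the modes do exchange energy, see Corollary~\ref{c:main}.

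We do not prove that the limit $N\to\infty$ is unique for a \emph{fixed} $\la$. This well-known problem stays open. Nor do we study the subsequent limit $L\to\infty$.

\subsection{Brief literature review}
The limit of discrete turbulence for smooth solutions of the damped/driven equation is due to Kuksin and Maiocchi \cite{KM} and Huang, Kuksin and Maiocchi \cite{HKM}. For the effective equation with a Schwartz forcing, the kinetic approximation was obtained in \cite{DKMV} for quasisolutions and in \cite{Dy} for exact solutions under a subcritical scaling. In other regimes the wave kinetic equation was derived, for fast decaying spectra, by Deng and Hani \cite{DH,DH2}. The weak coupling limit in thermal equilibrium was studied by Lukkarinen and Spohn \cite{LS} for the lattice equation, where the frequencies are bounded. In dimension one an averaging theorem for the Gibbs data is proved in \cite{BMT}. Flows with invariant Gaussian measures for the two-dimensional continuous resonant equation are studied in \cite{GHT}.

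The Gibbs dynamics of the NLS equation was constructed by Bourgain \cite{B94,B96} on $\T$ and, for the cubic equation, on $\T^2$. Deng, Nahmod and Yue treated all odd powers on $\T^2$ \cite{DNY1}, the local theory in the whole probabilistically subcritical range \cite{DNY2}, and Hartree equations on $\T^3$ \cite{DNY3}. The cubic wave equation on $\T^3$, solved in \cite{BDNY}, is subcritical as well. The cubic NLS equation on $\T^3$ is critical and is not covered by these methods \cite{DNY4}. Another critical problem, the completely integrable cubic equation on the circle with white noise data, is treated in the recent preprint \cite{WN}.

\subsection{Methods}
At the critical scaling no finite number of Picard iterates approximates the solution. We use instead that the law of the solution at each time is known, so that only single-time estimates are needed. The key one says that the expanding part of the linearization of \eqref{eff}, truncated at the frequency $N$, has norm $O(\ln N)$. Then the Galerkin flow expands at most by $N^{C\tau}$, while the discarded modes act on any given direction with a force $O(N^{-1/3})$. This gives convergence on a fixed time interval, which is iterated by invariance. The argument is close in spirit to Yudovich's theorem, to Bourgain's globalization \cite{B94} and to Cruzeiro's flows on Wiener space \cite{Cr}.

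There is no room here for the loss of a power of $\ln N$, which general inequalities for random tensors \cite{DNY2,BLNH} would cause. We avoid it by writing Gaussian variables through creation and annihilation operators. This classical representation was recently used for matrix concentration in \cite{BKNPW}.

To pass from \eqref{NLS} to \eqref{eff} we have to control the force which the high modes exert on a low one. Its variance diverges with $N$. We show that its time integrals are small by a normal form, in which the counterterm $c_N$ cancels a diverging contraction. This requires bounds for polynomials under $\rho$. They cannot come from a bound on the density, since $\Phi^4_3$ is singular to the free field (see \cite{BG2} for the real case). We get them from the variational method of Barashkov and Gubinelli \cite{BG} and the Poincar\'e inequality.

\subsection{Notation}
The letters $K,M,N$ denote the dyadic numbers $1,2,4,\dots$, and $\ell_K=1+\ln K$. The \emph{cube $K$} is the set $\{k\in\Z^3:|k|_\infty\le K\}$. We put $P_K=\Pi_K-\Pi_{K/2}$, where $\Pi_{1/2}=0$, and call the corresponding set of modes the \emph{shell $K$}. By $\|\cdot\|$ we denote Hilbert and operator norms. For a random $X$ we write $\|X\|_p=(\EE\|X\|^p)^{1/p}$. We set $\lan f,g\ran=\operatorname{Re}\int f\bar g\,dx$ and $\lan k\ran=\max(1,|k|)$. Constants $C,c>0$ may depend on $L$, but never on $\la$ or on the dyadic parameters.

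\section{Results in detail and schemes of their proofs}\label{s:detail}

\subsection{The flow of the effective equation}
Let $Y^N(a)=\Pi_NY(\Pi_Na)$ and let $\Phi^N_\tau$ be the flow of the equation $\dot a=iY^N(a)$. It is Hamiltonian on the cube $N$, conserves there $\sum|a_k|^2$ and $\sum\om_k|a_k|^2$, and does not move the other modes. Hence it is global and preserves $\mu$.

By Proposition~\ref{p:tail} below, $Y^N_k$ converges in $L^2(\mu)$ and almost everywhere. We define $Y_k$ as this limit, and as zero where the limit does not exist. A \emph{$\mu$-solution} is a random process $a(\tau)$, $\tau\in\R$, with continuous components, such that $a(\tau)$ has the law $\mu$ for each $\tau$ and almost surely
\[
a_k(\tau)=a_k(0)+i\int_0^\tau Y_k(a(s))\,ds\qquad\forall k,\tau .
\]
It is not assumed that $a(\tau)$ is a function of $a(0)$. We denote by $\mathfrak X$ the space $C(\R,\C)^{\Z^3}$ with the locally uniform convergence of each component.

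\begin{theorem}\label{t:flow}
For $\mu$-a.e.\ $a$ the curves $\tau\mapsto\Phi^N_\tau a$ converge in $\mathfrak X$ to a curve $\tau\mapsto\Phi_\tau a$. For any $T>0$ there is $\kappa>0$ such that
\begin{equation}\label{rate}
\EE_\mu\sup_{|\tau|\le T}\big|(\Phi^N_\tau a-\Phi_\tau a)_k\big|\le C_{T,k}N^{-\kappa}.
\end{equation}
If $a$ has the law $\mu$, then $\Phi_\tau a$ is a $\mu$-solution. Every $\mu$-solution almost surely equals $\Phi_\tau a(0)$ for all $\tau$. Finally, $\Phi_{\tau+s}=\Phi_\tau\circ\Phi_s$ a.e., for all $\tau,s$.
\end{theorem}

Since the field $iY^N$ is Hamiltonian, $dY^N(a)w=Hw+Q^N\bar w$, where the matrix $H$ is Hermitian and
\[
Q^N_{kl}(a)=\sum_{m,j}\chi(k,l,m,j)\,a_ma_j-\de_{kl}a_k^2,
\]
with all indices in the cube $N$. Only $Q^N$ can increase $\|w\|$. The theorem rests on two estimates.

\begin{proposition}\label{p:log}
Under the measure $\mu$ we have $\|Q^N\|_p\le C(\ell_N+p)$ for all $p\ge1$. Consequently, $\EE_\mu e^{c\|Q^N\|}\le CN$.
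\end{proposition}

\begin{proposition}\label{p:tail}
Let $\xi=\Pi_M\xi$ be a vector depending only on $\Pi_Ma$. Then under the measure $\mu$, for all $N\ge M$,
\[
\big\|\lan\xi,Y^N-Y^M\ran\big\|_2\le CM^{-1/3}\|\xi\|_4 .
\]
\end{proposition}

\subsection{The main result}

\begin{theorem}\label{t:main}
Let $u$ solve \eqref{NLS} and let $u(0)$ have the law $\rho_{\la,N}$. Along any sequence with $\la\to0$ and $N\to\infty$, the processes $a^{\la,N}$ converge in law in $\mathfrak X$ to $(\Phi_\tau a)_{\tau\in\R}$, where $a$ has the law $\mu$. The expectation of any polynomial in finitely many variables $a^{\la,N}_k(\tau)$ and their conjugates converges too.
\end{theorem}

\begin{corollary}\label{c:main}
Under the same limit the following holds for every $k$.

\smallskip
(1) The solution is asymptotically a function of its initial data: for any $T$,
\[
\lim_{M\to\infty}\limsup_{\la,N}\ \EE\min\Big(1,\sup_{|\tau|\le T}\big|a_k^{\la,N}(\tau)-(\Phi^M_\tau u(0))_k\big|\Big)=0 .
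\]

(2) Let $f\ge0$ be a bounded continuous function of finitely many modes with $\EE_\mu f=1$. If the law of $u(0)$ is proportional to $f\rho$, then for every $\tau$ the energy spectrum $\EE|u_k(\tau/\la)|^2$ converges to $\int|(\Phi_\tau a)_k|^2f(a)\,d\mu$.

\smallskip
(3) For the Gibbs data, as $\tau\to0$,
\[
\lim_{\la,N}\EE\big(|u_k(\tau/\la)|^2-|u_k(0)|^2\big)^2=4\tau^2\sum_{l,m,j}\chi(k,l,m,j)\,n_kn_ln_mn_j+o(\tau^2).
\]
\end{corollary}

\begin{remark}
The proof shows that for a fixed small $\la$ the processes $a^{\la,N}$ are tight as $N\to\infty$. By a diagonal argument, any family of their limit points converges to $\Phi_\tau a$ as $\la\to0$.
\end{remark}

\subsubsection*{\underline{Scheme of the proof of Theorem~\ref{t:main}}}
We show that the family $a^{\la,N}$ is tight and that its limit points are $\mu$-solutions. Then Theorem~\ref{t:flow} applies. All that we need to know about the Gibbs measure is collected in the next statement. Wick polynomials are understood with respect to $\mu$.

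\begin{proposition}\label{p:gibbs}
For any $\epsilon>0$ there is $\la_\epsilon>0$ such that the following holds for $\la\le\la_\epsilon$, $K\le K'\le N$, $p\ge1$ and any polynomial $F$ in $\Pi_{K'}u$ and its conjugate.

(1) If $\deg F\le3$, then $\|F\|_{L^p(\rho)}\le C_{p,\epsilon}K'^\epsilon\|F\|_{L^2(\mu)}$.

(2) If $F$ is a homogeneous Wick polynomial of degree $5$, and each of its monomials has at least two indices in the cube $K$, then $\|F\|_{L^p(\rho)}\le C_{p,\epsilon}K^{1/2}K'^\epsilon\|F\|_{L^2(\mu)}$.

(3) If $f$ is a real $1$-Lipschitz function of $\Pi_Ku$, then $|\EE_\rho f-\EE_\mu f|\le C_\epsilon\sqrt\la$.
\end{proposition}

Let $\cM_K(u)=\|\Pi_Ku\|^2-\sigma_K$. The quantity $\cM=\cM_N(u)$ is conserved and is invariant under the rotations $u\mapsto e^{i\theta}u$. So $w(t)=e^{2i\la\cM t}u(t)$ has the law $\rho$ for all $t$. It is a stationary solution of the Wick-ordered equation
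\begin{equation}\label{w-eq}
\dot w_k=i\om_kw_k+i\la\cB_k^N(w),\qquad
\cB^K_k(w)=\sum_{k_1+k_2-k_3=k,\ |k_i|_\infty\le K}\wick{w_{k_1}w_{k_2}\bar w_{k_3}}+\la c_Kw_k .
\end{equation}
The force exerted by the shell $K$ is $D^K=\cB^K-\cB^{K/2}$. It is of order one for every $K$, but its time integrals are small.

\begin{proposition}\label{p:force}
There is $\la_0>0$ such that for $\la\le\la_0$, $4\le K\le N$, $|k|_\infty\le\sqrt K$, $p\ge1$ and $|t-s|\le1$,
\[
\Big\|\int_s^te^{-i\om_kr}D_k^K(w(r))\,dr\Big\|_p\le C_pK^{-1/8}|t-s|^{2/3}.
\]
\end{proposition}

\subsubsection*{\underline{Organization of the sequel}}
The four propositions are proved in Section~\ref{s:est} and the theorems in Section~\ref{s:proofs}. Appendix~\ref{a:lattice} contains elementary bounds for lattice sums, and Appendix~\ref{a:var} the variational estimate for $\rho$.

\section{Estimates}\label{s:est}

\subsection{Estimate for the linearized operator}
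Let $h(k,l,m,j)$ be a real kernel with finite support, in which $k$ takes at most $D$ values. Consider the matrix $X_{kl}=\sum_{m,j}h(k,l,m,j)g_mg'_j$, where $g,g'$ are independent standard complex Gaussian vectors. A \emph{flattening} of $h$ is a matrix obtained by making $k$ a row index, $l$ a column index, and each of $m,j$ an index of either kind. Let $\sigma$ be the largest norm of the four flattenings. We also need five symmetric matrices:
\begin{align*}
E^1[(l',m),(l,m')]&=\textstyle\sum_{k,j}h(k,l',m',j)\,h(k,l,m,j),\\
E^2[(l',j),(l,j')]&=\textstyle\sum_{k,m}h(k,l',m,j')\,h(k,l,m,j),\\
E^3[(l',m,j'),(l,m',j)]&=\textstyle\sum_{k}h(k,l',m',j')\,h(k,l,m,j),\\
E^4[(l',m,j),(l,m',j')]&=\textstyle\sum_{k}h(k,l',m',j')\,h(k,l,m,j),\\
E^5[(k,m,j'),(k',m',j)]&=\textstyle\sum_{l}h(k,l,m,j)\,h(k',l,m',j').
\end{align*}
Let $e_1$ be the largest norm of $E^1,E^2,E^3$, and $e_2$ that of $E^4,E^5$. Here the maximum is taken also over the two kernels $h(k,l,m,j)$ and $h(l,k,m,j)$.

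\begin{lemma}\label{l:fock}
For any integer $p\ge1$,
\[
\|X\|_{2p}\le CD^{1/2p}\min\big(p\sigma,\ (\sigma^2+pe_1+p^2e_2)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
On polynomials in the Gaussian $L^2$-space, the multiplication by $g_m$ equals $\partial_m^*+\bar\partial_m$, where $\partial_m=\partial/\partial g_m$ and $\bar\partial_m=\partial/\partial\bar g_m$. Each of these two families, say $\alpha_m$, satisfies $\alpha_{m'}\alpha_m^*=\de_{mm'}+\alpha_m^*\alpha_{m'}$, and
\begin{equation}\label{number}
\textstyle\sum_m\|\alpha_m\phi\|^2\le r\|\phi\|^2\quad\text{if $\phi$ has degree at most $r$ in $g,\bar g$}.
\end{equation}
The same holds for $g'$, and the operators for $g$ commute with those for $g'$. The number $\EE\operatorname{tr}(XX^*)^p$ is a sum of $D$ diagonal matrix elements of the operator $(XX^*)^p$ on constant vectors. Only polynomials of degree at most $2p$ in each of $g,g'$ occur in its computation. So it suffices to bound the norm of $X$ on vectors of such polynomials.

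Let $A_{mj}$ be the matrix $h(\cdot,\cdot,m,j)$. The operator $X$ is a sum of four terms. Up to passing to the adjoint, which interchanges $k$ and $l$, each of them has the form
\[
T=\sum A_{mj}\,\alpha_m^*\beta_j^*\qquad\text{or}\qquad T'=\sum A_{mj}\,\alpha_m^*\beta_j,
\]
where $\alpha$ acts on $g$ and $\beta$ on $g'$. We use the following consequence of \eqref{number}. Suppose that an operator contains $q\le4$ factors $\alpha,\beta$, with the starred ones on the left. Move these to the left argument of the scalar product. Then the norm is at most $(Cp)^{q/2}$ times the norm of the matrix of coefficients, where the indices of the starred factors label rows and the others label columns. Applied to $T$ and $T'$, this gives the bound $Cp\sigma$. Next,
\[
T^*T=\sum A_{m'j'}^{t}A_{mj}(\de_{mm'}+\alpha_m^*\alpha_{m'})(\de_{jj'}+\beta_j^*\beta_{j'}),
\]
so $\|T\|^2\le C(\sigma^2+p\|E^1\|+p\|E^2\|+p^2\|E^4\|)$. Put $\Gamma_j=\sum_mA_{mj}\alpha_m^*$. Then
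\[
T'T'^*=\sum_j\Gamma_j\Gamma_j^*+\sum A_{mj}A^t_{m'j'}\,\alpha_m^*\beta_{j'}^*\alpha_{m'}\beta_j .
\]
The last sum has norm at most $Cp^2\|E^5\|$. The norm of the first is bounded by that of the block matrix
\[
\Gamma_{j'}^*\Gamma_j=\sum_{m,m'}A^t_{m'j'}A_{mj}(\de_{mm'}+\alpha_m^*\alpha_{m'}),
\]
that is, by $\sigma^2+Cp\|E^3\|$.
\end{proof}

By the decoupling inequality \cite[Theorem 3.1.1]{PG}, the $L^p$-norms of $\sum_{m\ne j}A_{mj}g_mg_j$ and $\sum_{m\ne j}A_{mj}g_m\bar g_j$ are at most an absolute constant times that of $X$. So the lemma applies to these matrices too. We fix a total order $\prec$ on $\Z^3$ in which $|k|_\infty$ does not decrease.

\begin{proof}[Proof of Proposition~\ref{p:log}]
\emph{Step 1: one shell.} Assume that $|h|\le\chi\sqrt{n_mn_j}$, and that $h$ vanishes unless $j$ is in the shell $K$ and $m$ is in the cube $K$. These assumptions are symmetric in $k,l$. Since $|k|^2+|l|^2=|m|^2+|j|^2$, we have $|k|,|l|\le3K$. We claim that
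\begin{equation}\label{params}
\sigma^2\le C\ell_K,\qquad e_1\le C,\qquad e_2\le CK^{-1/3}.
\end{equation}

We apply the Schur test to the matrices $E^i$ and to the Gram matrices of the flattenings. As the weight of a multi-index we take the product of $\sqrt n$ over its entries among $m,m',j,j'$. Then the norm is at most the supremum, over the row indices, of the following sum. It runs over all admissible pairs of rectangles with the given row indices, and each of the remaining vertices $m,m',j,j'$ carries the factor $n$.

Three vertices of a rectangle determine the fourth. If a side is given, each other vertex lies in a plane. If a diagonal is given, it lies on a sphere. We use Lemma~\ref{l:lattice} and the bound $n_j,n_{j'}\le CK^{-2}$. In particular, the sum of $n_j$ over a plane is at most $C$, and over a sphere at most $CK^{-1/3}$.

$\bullet$ \emph{Flattenings.} If one index, say $l$, is separated from the other three, the Gram matrix is diagonal. The point $j$ lies in a plane orthogonal to $m-l$. So by Lemma~\ref{l:lattice}(2,3) the sum is at most $C\sum_mn_m/\hgt(m-l)\le C\ell_K$. If the pair $(k,m)$ is separated from $(l,j)$, we sum $n_j$ over a plane and then $n_{m'}$ over a plane, and get $C\ell_K$. The other two flattenings are symmetric to these.

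$\bullet$ $E^1$. The vector $l'-m'=j-k$ is orthogonal to $m'-k$ and $m-k$, and so to $m-m'$. Hence $m'$ lies on the sphere with the diameter $l'm$. Given $m'$, the point $j$ lies in a plane. The sum is at most $C$.

$\bullet$ $E^2$. In the same way $j'$ lies on a sphere and then $m$ lies in a plane. The sum is at most $CK^{-1/3}\ell_K\le C$.

$\bullet$ $E^3$. The side $l'j'$ is given, so $m'$ lies in a plane, and $m-k=z-m'$ with the fixed $z=m+l'-j'$. The point $j$ lies in a plane orthogonal to this vector. The sum is at most $C\sum_{m'}n_{m'}/\hgt(m'-z)\le C$, by the second bound of Lemma~\ref{l:lattice}(3).

$\bullet$ $E^4$. There are at most $CK^{5/3}$ points $k$ on the sphere with the diameter $mj$. Then $m'$ lies on the sphere with the diameter $kl'$, and $n_{j'}\le CK^{-2}$. The sum is at most $CK^{-1/3}$.

$\bullet$ $E^5$. Choose $m'$ first, which costs $\sum n_{m'}\le CK$. The point $l$ lies in the plane determined by the side $km$, and on the sphere with the diameter $m'j'$. There are at most $CK^{2/3}$ such points, and $n_j\le CK^{-2}$. The sum is at most $CK^{-1/3}$.

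This proves \eqref{params}. We apply Lemma~\ref{l:fock} with $p+\lceil\ell_K\rceil$ in place of $p$, which makes the dimensional factor bounded. This gives
\begin{equation}\label{one-shell}
\|X\|_{2p}^2\le C(\ell_K+p+p^2K^{-1/3}).
\end{equation}

\emph{Step 2: summation.} The diagonal part of $Q^N$ has the norm $\max|a_k|^2$. Its $L^p$-norm for integer $p\ge2$ is at most $(p!\sum n_k^p)^{1/p}\le Cp$. The remaining part equals $2\sum_K(Q'_K+Q''_K)$. Here both matrices collect the terms with $m\prec j$ and $j$ in the shell $K$, and $|k|\le|l|$ in $Q'_K$, while $|k|>|l|$ in $Q''_K$. They satisfy \eqref{one-shell}.

In $Q'_K$ we have $|j|/2\le|l|\le3K$, so each column is used by a bounded number of the matrices $Q'_K$. By the Cauchy inequality $\|\sum Q'_K\|^2\le C\sum\|Q'_K\|^2$. The same holds for $Q''_K$, with rows instead of columns. Summing \eqref{one-shell} over $K\le N$ we get $\|Q^N\|^2_{2p}\le C(\ell_N^2+p\ell_N+p^2)$. The exponential bound follows by expanding the exponential.
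\end{proof}

\subsection{Influence of the high modes in the effective equation}

\begin{proof}[Proof of Proposition~\ref{p:tail}]
It suffices to bound $\lan\xi,Y^K-Y^{K/2}\ran$ by $CK^{-1/3}\|\xi\|_4$ for $K>M$. The three indices of a monomial in this difference are distinct, and the $\prec$-largest of them, $z$, lies in the shell $K$. So for $k$ in the cube $M$
\[
Y^K_k-Y_k^{K/2}=\sum_z\big(Z_{kz}g_z+Z'_{kz}\bar g_z\big),
\]
where $Z_{kz},Z'_{kz}$ and $\xi$ depend only on the variables preceding $g_z$. By orthogonality,
\[
\EE\lan\xi,Y^K-Y^{K/2}\ran^2\le\EE\big(\|Z\|^2+\|Z'\|^2\big)\|\xi\|^2 .
\]
The matrices $Z,Z'$ are quadratic in the Gaussian variables. Their kernels are supported by rectangles and bounded by $CK^{-1}\sqrt{n_xn_y}$, where $x,y$ are the two vertices other than $k,z$.

Let us bound the flattenings as above. If one of $k,z$ is given, then at least one of $x,y$ is adjacent to it. The sum over that vertex costs $CK$, and then the other lies in a plane. The total is $CK^{-2}K\ell_K$. If two vertices are separated from the other two, we sum twice over a plane or a sphere and get $CK^{-2}\ell_K^2$. Thus $\sigma^2\le C\ell_K/K$. The first bound of Lemma~\ref{l:fock} with $p=20$ gives $\|Z\|_4+\|Z'\|_4\le CK^{-1/3}$.
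\end{proof}

\subsection{Gaussian fields and Wick products}\label{s:gauss}
We switch on the shells one after another. Let $I_K=[\log_2K,\log_2K+1)$. For $t\in I_K$, $K\le N$, let $J_t$ be the Fourier multiplier $\sqrt n\,P_K$. Let $b_t$ be a Brownian motion in $\Pi_NL^2$ with independent complex components, $\EE|b_{t,k}|^2=t$. Set
\begin{gather*}
W_t=\int_0^tJ_s\,db_s,\qquad B_t=\wick{|W_t|^2W_t},\qquad S_tf=2\,\wick{|W_t|^2}f+W_t^2\bar f,\\
U=\int J_t^2B_t\,dt,\qquad \Psi=W-\la U .
\end{gather*}
Here the Wick ordering refers to the law of $W_t$, and we omit the index $t$ at the final time. The field $W$ has the law $\Pi_N\mu$. The processes $B_t$ and $S_t$ are martingales. The real-linear operator $S_t$ is the derivative of $B_t$ in $W_t$, and it is symmetric with respect to $\lan\cdot,\cdot\ran$.

We call a \emph{form} of degree $r$ and momentum $q$ a sum
\[
\sum_{\pm k_1\pm\dots\pm k_r=q}\theta(k_1,\dots,k_r)\,\wick{W^\pm_{t_1,k_1}\cdots W^\pm_{t_r,k_r}},\qquad|\theta|\le C,
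\]
where the signs are fixed, $W^+=W$ and $W^-=\bar W$. Its squared $L^2$-norm is at most $C\sum n_{k_1}\cdots n_{k_r}$. By Lemma~\ref{l:conv} this is at most $C/\lan q\ran$ for $r=1,2$. For $r=3$ it is at most $C\ell_{K'}$, provided that one of the indices is confined to the cube $K'$.

\begin{lemma}\label{l:product}
For $j$ in the cube $K$, let $F_j$ be a form of degree $1$ or $2$ and momentum $q-j$, and let $F'_j$ be a form of degree $2$ or $3$ and momentum $q'+j$. The degrees, signs and times do not depend on $j$. Assume that all indices of the forms $F'_j$ lie in a cube $K'\ge K$, and that in one of the two families they all lie in the cube $K$. Then, in the Wick expansion of $\sum_jF_jF'_j$, the terms with at most one contraction have $L^2$-norm at most $CK\ell_{K'}$.
\end{lemma}

\begin{proof}
The value of $j$ is determined by the indices of $F_j$. So the squared norm of the term without contractions is at most $C\ell_{K'}\sum_j\lan q-j\ran^{-1}\le CK^2\ell_{K'}$. In a term with one contraction we first sum over the contracted index, which lies in the cube $K$. This gives $CK$ times a form of degree at most $3$ and momentum $q+q'$, with an index in the cube $K'$.
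\end{proof}

Fix $0<\de\le1/100$; constants may now depend on $\de$. By $\Xi\ge1$ we denote various random variables whose moments are all bounded uniformly in $\la,N$. We will often use the following consequence of hypercontractivity. Suppose that for each $K$ we have at most $CK^C$ Gaussian polynomials of bounded degree, with $L^2$-norms at most $\eta_K$. Then all of them are bounded by $\Xi K^\de\eta_K$, with a single $\Xi$. Since forms with different momenta are orthogonal, we get in this way
\begin{equation}\label{basic}
\|P_KW\|_{L^\infty}\le\Xi K^{\frac12+\de},\qquad\|P_KU\|_{L^\infty}\le\Xi K^{-\frac12+\de},\qquad\sup_t\|\Pi_KS_t\Pi_K\|\le\Xi K^{1+\de}.
\end{equation}
Indeed, the sup-norms can be estimated on a grid of $CK^3$ points, and $\EE|U_k|^2\le Cn_k^2\ell_K$ in the shell $K$. In the last bound only the modes of $\wick{|W_t|^2}$ and $W_t^2$ from the cube $2K$ matter. Their total variance is at most $CK^2$, and the supremum in $t$ is handled by the Doob inequality.

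\subsection{Polynomials under the Gibbs measure}
Denote $\|R\|_*=\|R\|_{H^{1-2\de}}$. The next statement is proved in Appendix~\ref{a:var}.

\begin{proposition}\label{p:var}
Let $\la$ be small in terms of $\de$, and let $f$ be a continuous real function on $\Pi_NL^2$ with at most linear growth. Then
\[
\ln\EE_\rho e^f\le C\la+\sup_R\EE\big[f(\Psi+R)-c\|R\|_*^2\big],
\]
where $R$ runs over the square integrable random elements of $\Pi_NL^2$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:gibbs}]
To get (3), we apply Proposition~\ref{p:var} to $\theta f$ and use the Jensen inequality. This gives $\theta(\EE_\rho f-\EE_\mu f)\le C(\la+|\theta|\la+\theta^2)$, and we take $\theta=\pm\sqrt\la$.

In (1) and (2) we may assume that $F$ is a homogeneous Wick polynomial of degree $r$ and that $\|F\|_{L^2(\mu)}=1$. We regard it as a function of the variables $u_k/\sqrt{n_k}$, $|k|_\infty\le K'$. Its derivatives $\nabla^iF$ in these variables are measured in the Hilbert--Schmidt norm. Let $\psi_k=\Psi_k/\sqrt{n_k}$.

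\emph{Step 1: the Poincar\'e inequality.} Shift $b_t$ by $\int_0^th_s\,ds$, where $\int\|h_s\|^2ds=1$, and denote by $\partial_h$ the corresponding derivative. Then $\partial_hW_t=H_t:=\int_0^tJ_sh_s\,ds$, and $\|H_t\|\le\|n^{-1/2}H_t\|\le1$. Also $\partial_hU=\int J_t^2S_tH_t\,dt$. So by \eqref{basic}
\begin{equation}\label{dU}
\|n^{-1/2}\Pi_{K'}\partial_hU\|\le\Xi K'^\de\sup_t\|H_t\|,\qquad\|\partial_h\psi\|\le\Xi K'^\de .
\end{equation}
The Gaussian Poincar\'e inequality (see \cite{Pi}) states that $\|X-\EE X\|_p\le C_p\|DX\|_p$ for a Hilbert-valued polynomial $X$, where the derivative $DX$ is taken with its Hilbert--Schmidt norm. Applying it successively to $\nabla^iF(\psi)$, $\nabla^{i+1}F(\psi),\dots$, we get
\begin{equation}\label{poinc}
\max_i\|\nabla^iF(\psi)\|_p\le C_pK'^{5\de}\max_i\|\EE\nabla^iF(\psi)\| .
\end{equation}

\emph{Step 2: the expectations.} Let $T_s$ be the tensor formed by the expectations of the Wick monomials of degree $s$, evaluated at $\psi$. Up to a constant, $\EE\nabla^iF(\psi)$ is the contraction of the kernel of $F$ with $T_{r-i}$. The law of $\Psi$ is invariant under translations and under the rotations $e^{i\theta}$. So $T_s=0$ for odd $s$, and the only non-zero entries of $T_2$ are
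\[
\EE|\psi_k|^2-1=\la^2\EE|U_k|^2/n_k\le Cn_k\ln(2+|k|).
\]
They are square summable. Hence for $r\le3$ the right-hand side of \eqref{poinc} is at most $C_pK'^{5\de}$.

In the case (2) we also need $T_4$, but only its entries with an index $j$ in the cube $K$. For a fixed $j$, their Hilbert--Schmidt norm is bounded by a constant times the supremum of
\[
\big|\EE\big[\bar\psi_jF_3(\psi)-(\partial_jF_3)(\psi)\big]\big|
\]
over cubic Wick polynomials $F_3$ of unit norm. The replacement of $\psi_j$ by $g_j=W_j/\sqrt{n_j}$ costs $C\sqrt{n_j\ell_K}\,\|F_3(\psi)\|_2$. Let $h_t=e^{ij\cdot x}$ on the interval $I_M$ of the shell containing $j$, and $h_t=0$ elsewhere. Integration by parts gives
\[
\EE\,\bar g_jF_3(\psi)=\tfrac12\EE(\partial_h-i\partial_{ih})F_3(\psi).
\]
The derivative of $W$ produces exactly $(\partial_jF_3)(\psi)$. Since now $\|H_t\|\le\sqrt{n_j}$, by \eqref{dU} the derivative of $U$ produces at most $\Xi K'^\de\sqrt{n_j}\,\|\nabla F_3(\psi)\|$. By the case $r=3$, the supremum is at most $CK'^{6\de}\sqrt{n_j}$. The sum of $n_j$ over the cube $K$ is at most $CK$. So in the case (2) the right-hand side of \eqref{poinc} is at most $C_pK^{1/2}K'^{11\de}$.

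\emph{Step 3.} Let $\Lambda=K'^{10\de}\max_i\|\nabla^iF(\psi)\|_2$ and $f=|F/\Lambda|^{1/5}$. We have $\|n^{-1/2}\Pi_{K'}R\|\le CK'^{2\de}\|R\|_*$. So by the Taylor formula $f(\Psi+R)\le\zeta(1+\|R\|_*)$, where $\zeta$ does not depend on $R$ and $\EE\zeta^2\le C$. Proposition~\ref{p:var} yields $\EE_\rho e^f\le C$. Hence $\|F\|_{L^p(\rho)}\le C_p\Lambda$, and it remains to take $21\de\le\epsilon$.
\end{proof}

\subsection{Time integrals of the high-frequency force}

\begin{proof}[Proof of Proposition~\ref{p:force}]
We use Proposition~\ref{p:gibbs} with $\epsilon=10^{-4}$. We write $w_i,n_i,\om_i$ for $w_{k_i},n_{k_i},\om_{k_i}$, and
\[
\Omega=\om_1+\om_2-\om_3-\om_k=-2(k_1-k)\cdot(k_2-k).
\]
With the notation \eqref{dK},
\[
D^K_k=\sum\wick{w_1w_2\bar w_3}+\la d_K(0)w_k .
\]
The sum is over the triples with $k_1+k_2-k_3=k$ which lie in the cube $K$, but not entirely in the cube $K/2$. We call a triple \emph{near} if $|\Omega|\le K^{5/3}$, and \emph{far} otherwise.

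\emph{Step 1: near triples.} We claim that
\begin{equation}\label{near}
\sum_{\rm near}n_1n_2n_3\le CK^{-1/3}\ell_K .
\end{equation}
We may assume that $K$ is large and $|k_1|\le|k_2|$. Since $|k_3|^2=|k_1|^2+|k_2|^2+O(K^{5/3})$, both $|k_2|$ and $|k_3|$ are at least $cK$. For a given $k_1$ there are at most $CK^{11/3}/\lan k_1-k\ran$ admissible points $k_2$. Now \eqref{near} follows from Lemma~\ref{l:conv}.

\emph{Step 2: the normal form.} In a far triple $k_1,k_2\ne k_3$, so the Wick ordering is trivial. Set
\[
G=G_k^K=\sum_{\rm far}\frac{w_1w_2\bar w_3}{i\Omega},\qquad
\mathcal G[f]=\sum_{\rm far}\frac{2f_{k_1}w_2\bar w_3-w_1w_2\bar f_{k_3}}{\Omega}.
\]
By \eqref{w-eq}, $(\frac d{dt}-i\om_k)G=\sum_{\rm far}w_1w_2\bar w_3+\la\mathcal G[\cB^N]$. Let $K'=\min(N,K^{128})$. Then
\begin{equation}\label{nf}
D_k^K=\Big(\frac d{dt}-i\om_k\Big)G+E-\la\,\mathcal G[\cB^N-\cB^{K'}],
\end{equation}
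where
\[
E=E^K_k=\sum_{\rm near}\wick{w_1w_2\bar w_3}+\la d_K(0)w_k-\la\,\mathcal G[\cB^{K'}].
\]
The linear part of $\cB^{K'}$ contributes $i\la c_{K'}G$ to $\mathcal G[\cB^{K'}]$. Its cubic part contributes $K^{-5/3}$ times two sums as in Lemma~\ref{l:product}. There the terms with no contraction and with one contraction have $L^2(\mu)$-norms at most $CK^{-2/3}\ell_K$. Items (2) and (1) of Proposition~\ref{p:gibbs}, respectively, apply to them. The term with two contractions is $w_k$ times
\[
\sum_{\rm far}\frac{4n_2n_3-2n_1n_2}{\Omega}
=2\sum_{\rm far}n_1n_2n_3\,\frac{\om_1+\om_2-\om_3}{\Omega}
=2\sum_{\rm far}n_1n_2n_3\Big(1+\frac{\om_k}\Omega\Big).
\]
Here we used that $n_k=1/\om_k$. By \eqref{near} and Lemma~\ref{l:conv} this number equals $d_K(0)+O(K^{-1/3}\ell_K)$, so it cancels the counterterm in $E$. Since $128\epsilon<\frac16-\frac17$, we obtain
\[
\|E\|_{L^p(\rho)}\le C_pK^{-1/7},\qquad\|G\|_{L^p(\rho)}\le C_pK^{-3/2}.
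\]
Also $D^K_k$, and $\cB_j^K$, $w_j$ with $j$ in the cube $K$, have $L^p(\rho)$-norms at most $C_pK^{1/9}$. By stationarity there is a single $\Xi$ such that, for all $K,k,j$ as above,
\begin{equation}\label{L12}
|D^K_k|_{12}+|\cB^K_j|_{12}+|w_j|_{12}\le\Xi K^{1/8},\qquad|E^K_k|_{12}\le\Xi K^{-1/8},\qquad|G^K_k|_{12}\le\Xi K^{-1}.
\end{equation}
Here $|\cdot|_{12}$ is the norm in $L^{12}(0,1)$ along the solution. We fix this $\Xi$.

\emph{Step 3: downward induction.} Let $X^K_k(t)=\int_0^te^{-i\om_kr}D_k^K\,dr$. Let $x_K$ be the largest, over $|k|_\infty\le\sqrt K$, H\"older seminorm of $X^K_k$ on $[0,1]$ with the exponent $2/3$. For $|t-s|\le2/K$ the first bound in \eqref{L12} gives
\[
|X^K_k(t)-X_k^K(s)|\le\Xi K^{1/8}|t-s|^{11/12}\le C\Xi K^{-1/8}|t-s|^{2/3}.
\]
For a longer interval we move each end inwards by at most $1/K$, to a point where $|G|\le\Xi K^{-11/12}$. Between the new ends we use \eqref{nf}. Thus
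\begin{equation}\label{xK}
x_K\le C_1\Xi K^{-1/8}+y_K,
\end{equation}
where $y_K$ is the largest H\"older seminorm of $\int_0^te^{-i\om_kr}\mathcal G[\cB^N-\cB^{K'}]\,dr$.

We show that $x_K\le2C_1\Xi K^{-1/8}$ for $K\ge C_2\Xi^2$, with a suitable $C_2$. If $K'=N$, then $y_K=0$ and this follows from \eqref{xK}. Let $K'=K^{128}<N$, and assume that the claim holds for all larger scales. For $j$ in the cube $K$,
\[
e^{-i\om_jt}w_j(t)=w_j(0)+i\la\int_0^te^{-i\om_jr}\cB_j^{K^2}dr+i\la\sum_{K^2<M\le N}X_j^M(t).
\]
So by \eqref{L12} and the induction hypothesis, $\|w_j\|_{C^{2/3}}\le C\Xi K^3$. Next,
\[
(\cB^N_j-\cB^{K'}_j)\,dr=e^{i\om_jr}\,d\sum_{K'<M\le N}X_j^M,
\]
and the last sum has H\"older seminorm at most $C\Xi K^{-16}$. By Young's inequality \cite{Yo}, the $2/3$-seminorm of $\int f\,dX$ is at most $C\|f\|_{C^{2/3}}$ times that of $X$. There are at most $CK^6$ triples, and the exponentials have $C^{2/3}$-norms at most $CK^2$. Hence
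\[
y_K\le CK^6K^2(\Xi K^3)^2\,\Xi K^{-16}=C\Xi^3K^{-2}.
\]
This is at most $C_1\Xi K^{-1/8}$ if $C_2$ is large, which completes the induction.

For $K<C_2\Xi^2$ we simply have $x_K\le\Xi K^{1/8}\le C\Xi^2K^{-1/8}$. So $x_K\le C\Xi^2K^{-1/8}$ for all $K$, and the proposition follows by stationarity.
\end{proof}

\section{Proofs of Theorems~\ref{t:flow} and \ref{t:main}}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:flow}}
We consider positive times; negative ones are treated in the same way.

\emph{Step 1: the Jacobian.} Let $\Lambda_M(a)=\int_0^{\tau_*}\|Q^M(\Phi_s^Ma)\|\,ds$. Then $\|d\Phi^M_\tau(a)\|\le e^{\Lambda_M(a)}$ for $0\le\tau\le\tau_*$. By the Jensen inequality, the invariance of $\mu$ and Proposition~\ref{p:log}, we can fix $\tau_*\in(0,1]$ such that for all $M$
\begin{equation}\label{jac}
\EE_\mu e^{4\Lambda_M}\le\EE_\mu e^{4\tau_*\|Q^M\|}\le CM^{1/3}.
\end{equation}

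\emph{Step 2: a short interval.} We say that $a(\tau)$ is a process of level $N$ if $a(\tau)=\Phi^N_\tau a(0)$ and $a(0)$ has the law $\mu$. A $\mu$-solution is a process of level $\infty$, with $Y^\infty=Y$. Proposition~\ref{p:tail} extends to $N=\infty$ by the Fatou lemma. For a process of level $N\ge M$,
\[
\frac d{ds}\Phi^M_{\tau-s}\big(\Pi_Ma(\tau_0+s)\big)=d\Phi^M_{\tau-s}(\Pi_Ma)\;i\big(\Pi_MY^N-Y^M\big)(a),\qquad a=a(\tau_0+s).
\]
The real and imaginary parts of each component of the right-hand side have the form $\lan\xi,Y^N-Y^M\ran$. Here $\xi$ depends only on $\Pi_Ma$, and $\|\xi\|_4\le CM^{1/12}$ by \eqref{jac}. So by Proposition~\ref{p:tail}
\begin{equation}\label{short}
\big\|a_k(\tau_0+\tau)-(\Phi^M_\tau a(\tau_0))_k\big\|_2\le CM^{-1/4},\qquad|k|_\infty\le M,\quad0\le\tau\le\tau_* .
\end{equation}

\emph{Step 3: stability.} Call $x=\Pi_Ma$ \emph{good} if $\|x\|\le M$ and $\Lambda_M(x)\le\ln M$. By \eqref{jac}, and since $\sigma_M\le CM$, this fails with probability at most $C/M$. Let $x$ be good, let $x'=\Pi_Mx'$ satisfy $\|x'-x\|\le M^{-7}$, and let $z=\Phi^M_\tau x'-\Phi^M_\tau x$. The trilinear map which defines $Y^M$ has norm at most $CM^3$. So, as long as $\|z\|\le M^{-4}$,
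\[
\tfrac d{d\tau}\|z\|\le\big(\|Q^M(\Phi_\tau^Mx)\|+C\big)\|z\|.
\]
For large $M$ it follows that $\|z\|\le CM^{-6}$ on $[0,\tau_*]$.

\emph{Step 4: iteration.} Let $a,a'$ be processes of levels at least $N$ with $a(0)=a'(0)$, and let $\mathfrak d(\tau)=\sup_k\EE|a_k(\tau)-a'_k(\tau)|$. Take $M\le N$. For $k$ outside the cube $M$ the expectation is at most $2/M$. For $k$ in this cube we use \eqref{short} and Step 3. The assumptions of Step 3 at the time $\tau_0$ fail with probability at most $C/M+CM^{10}\mathfrak d(\tau_0)$. On that event we apply the Cauchy inequality and $n_k\le1$. Thus
\[
\sup_{0\le\tau\le\tau_*}\mathfrak d(\tau_0+\tau)\le CM^{-1/4}+C\big(M^{10}\mathfrak d(\tau_0)\big)^{1/2}.
\]
If $\mathfrak d(\tau_0)\le CN^{-\kappa}$ with $\kappa\le1$, the choice $M\sim N^{\kappa/11}$ gives the bound $CN^{-\kappa/44}$ on the next interval. Hence $\mathfrak d\le C_TN^{-\kappa(T)}$ on $[0,T]$.

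For any function $f$ and $0<\eta\le T$ we have $\sup|f|\le\eta^{-1}\|f\|_{L^1}+\eta^{1/2}\|\dot f\|_{L^2}$ on $[0,T]$. Since $\|\dot a_k\|_2+\|\dot a_k'\|_2\le C_k$, we conclude that
\begin{equation}\label{cauchy}
\EE\sup_{[0,T]}|a_k-a'_k|\le C_{T,k}N^{-\kappa(T)/3}.
\end{equation}

\emph{Step 5.} Applied to the levels $N$ and $2N$, the bound \eqref{cauchy} gives the almost sure convergence and \eqref{rate}. The limit has the law $\mu$ at each time. In the integral equation for $\Phi^N_\tau a$ we replace $Y^N_k$ by the polynomial $Y^M_k$, with an error $CM^{-1/3}$ in $L^2$. Then we let $N\to\infty$, and after that $M\to\infty$. This shows that the limit is a $\mu$-solution. Applied to the levels $N$ and $\infty$, the bound \eqref{cauchy} gives the uniqueness. The group law follows, since $\tau\mapsto\Phi_{\tau+s}a$ is a $\mu$-solution.\qed

\subsection{Proof of Theorem~\ref{t:main}}
\emph{Step 1: tightness.} Let $v_k(\tau)=e^{-i\om_k\tau/\la}w_k(\tau/\la)$, so that $a^{\la,N}=e^{-2i\cM\tau}v$. Fix $k$ and $K\ge\max(4,|k|_\infty^2)$. By \eqref{w-eq}, for $N\ge K$
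\begin{equation}\label{v-eq}
v_k(\tau)-v_k(\tau')=i\int_{\tau'}^\tau\Big(\sum e^{i\Omega s/\la}\,\wick{v_{k_1}v_{k_2}\bar v_{k_3}}+\la c_Kv_k\Big)ds+\mathcal R .
\end{equation}
The sum is over $k_1+k_2-k_3=k$ in the cube $K$, and $\mathcal R$ is the contribution of the forces $D^M$ with $M>K$. We divide the interval $[\tau'/\la,\tau/\la]$ into pieces of length at most one and apply Proposition~\ref{p:force}. Uniformly in $\la\le\la_0$ and $N$ we get
\begin{equation}\label{rem}
\|\mathcal R\|_p\le C_pK^{-1/8}\big(|\tau-\tau'|^{2/3}+|\tau-\tau'|\big).
\end{equation}
By Proposition~\ref{p:gibbs}(1), all moments of $v_k$ and of the integrand in \eqref{v-eq} are bounded. So $v$ is tight in $\mathfrak X$ by the Kolmogorov criterion. Since $\|\cM_M-\cM_{M/2}\|_{L^2(\mu)}\le CM^{-1/2}$, the same proposition gives
\begin{equation}\label{mass}
\|\cM-\cM_K(v(\tau))\|_2\le CK^{-1/3}\qquad\forall\tau .
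\end{equation}
Hence the pair $(v,\cM)$ is tight too.

\emph{Step 2: the limit points.} Let $(v^*,\cM^*)$ be a limit point. By the Skorokhod theorem we may assume that the convergence is almost sure. The vector $v(\tau)$ is obtained from a vector with the law $\rho$ by deterministic rotations of its components. These rotations preserve $\mu$ and the Lipschitz constants. So by Proposition~\ref{p:gibbs}(3) the law of $v^*(\tau)$ is $\mu$. By \eqref{mass} and the Fatou lemma, $\cM^*=\lim_K\cM_K(v^*(\tau))$ in $L^2$ and almost surely, for each $\tau$.

By the Riemann--Lebesgue lemma, the integrals of the terms with $\Omega\ne0$ in \eqref{v-eq} go to zero. The sum of the terms with $\Omega=0$ equals $Y^K_k(v)+2\cM_K(v)v_k$. We pass to the limit, keeping the bound \eqref{rem}, and then let $K\to\infty$. This gives
\[
v^*_k(\tau)=v^*_k(0)+i\int_0^\tau\big(Y_k(v^*)+2\cM^*v_k^*\big)ds .
\]
The corresponding limit of $a^{\la,N}$ is $a=e^{-2i\cM^*\tau}v^*$. It solves \eqref{eff}, because $Y(e^{i\theta}v)=e^{i\theta}Y(v)$. For each $\tau$ the angle $2\cM^*\tau$ is a rotation invariant function of $v^*(\tau)$, so $a(\tau)$ has the law $\mu$. Thus $a$ is a $\mu$-solution, and $a(\tau)=\Phi_\tau a(0)$ by Theorem~\ref{t:flow}. So all limit points have the same law. The moments converge since all moments of $|a_k^{\la,N}|=|w_k|$ are bounded.\qed

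\begin{proof}[Proof of Corollary~\ref{c:main}]
The map $\Phi^M_\tau$ is continuous, so (1) follows from Theorem~\ref{t:main} and \eqref{rate}. Item (2) follows from Theorem~\ref{t:main} and the moment bounds. For (3), note that the maps $F\mapsto F\circ\Phi_\tau$ form a strongly continuous unitary group in $L^2(\mu)$. So $|(\Phi_\tau a)_k|^2$ has at $\tau=0$ the $L^2$-derivative $-2\operatorname{Im}(\bar a_kY_k)$. By the Wick formula its variance is $4\sum\chi\,n_kn_ln_mn_j$.
\end{proof}

\appendix

\section{Bounds for lattice sums}\label{a:lattice}
For $0\ne u\in\Z^3$ let $\hgt(u)$ be the length of the primitive integer vector parallel to $u$.

\begin{lemma}\label{l:lattice}
Consider the points $m\in\Z^3$ with $|m|_\infty\le3K$.

(1) A circle contains at most $CK^{2/3}$ of them, and a sphere at most $CK^{5/3}$. The sum of $n_m$ over all these points is at most $CK$. Over a plane it is at most $C\ell_K$, and over a sphere at most $C$.

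(2) A plane orthogonal to $u\in\Z^3$, $0<|u|_\infty\le6K$, contains at most $CK^2/\hgt(u)$ of them.

(3) Uniformly in $z\in\Z^3$, we have $\sum_{m\ne z}n_m/\hgt(m-z)\le C\ell_K$. If $m$ is restricted to a plane, this sum is at most $C$.
\end{lemma}

\begin{proof}
(1) A circle projects bijectively to an ellipse in some coordinate plane. By Jarn\'{\i}k's theorem \cite{Ja}, a convex lattice polygon in a square of side $M$ has at most $CM^{2/3}$ vertices. A sphere is sliced into at most $CK$ circles. The bounds for the sums follow by the dyadic decomposition, since $n_m\le CM^{-2}$ in the shell $M$.

(2) The lattice $u^\perp\cap\Z^3$ has covolume $\hgt(u)$ and contains two independent vectors of length at most $\hgt(u)\le CK$. So it has a fundamental domain of diameter at most $CK$, and we compare the areas.

(3) Let $A$ be a subset of the cube $M$ and $1\le H\le M$. For a primitive $e$ with $|e|\le H$, the line $z+\Z e$ contains at most $CM/|e|$ points of $A$. Hence
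\[
\sum_{m\in A\setminus\{z\}}\frac1{\hgt(m-z)}\le\frac{|A|}H+\sum_{0<|e|\le H}\frac{CM}{|e|^2}\le\frac{|A|}H+CMH .
\]
For the whole cube we take $H=M$ and get $CM^2$. For a plane we take $H=\sqrt M$ and get $CM^{3/2}$. It remains to multiply by $CM^{-2}$ and sum over $M$.
\end{proof}

Let $n^K$ be the restriction of $n$ to the cube $K$, with $n^{1/2}:=0$. Set
\begin{equation}\label{dK}
d_K=2\big(n^K*n^K*n^K-n^{K/2}*n^{K/2}*n^{K/2}\big),\qquad\text{so that}\quad c_N=\sum_{K\le N}d_K(0).
\end{equation}

\begin{lemma}\label{l:conv}
For all $q\in\Z^3$,
\[
(n*n)(q)\le\frac C{\lan q\ran},\qquad\sum_{|m|_\infty\le K}\frac{n_m}{\lan m-q\ran}\le C\ell_K,\qquad
0\le d_K(q)\le C,\qquad|d_K(q)-d_K(0)|\le\frac{C|q|}K .
\]
\end{lemma}

\begin{proof}
The first bound is standard. The second follows from $n_m\lan m-q\ran^{-1}\le\lan m\ran^{-3}+\lan m-q\ran^{-3}$. Next, $d_K$ is the convolution of $\nu=n^K-n^{K/2}\le CK^{-2}$ with a non-negative function bounded by $C/\lan\cdot\ran$. The sum of $1/\lan\cdot\ran$ over any cube of side $CK$ is at most $CK^2$, and over any coordinate section of such a cube it is at most $CK$. Under a unit shift, $\nu$ changes by at most $CK^{-3}$ outside a bounded number of coordinate sections. This gives the last two bounds.
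\end{proof}

\section{Proof of Proposition~\ref{p:var}}\label{a:var}
The argument follows Barashkov and Gubinelli \cite{BG}. We give it in full because we need a complex field, a sharp cutoff and the dependence on $\la$. We use the notation of Section~\ref{s:gauss}. Set
\[
\Pi^\flat_K=\sum_{M<K^{1/10}}P_M,\qquad\cS=\sum_{K\le N}P_KS\,\Pi_K^\flat .
\]

\subsection{Random estimates}
\begin{lemma}\label{l:stoch}
For $|q|_\infty\le K/2$ and $f=\Pi_K^\flat f$,
\begin{gather}
\big|(W^\pm P_KU)_q\big|+\big|(SP_KU)_q-d_K(0)W_q\big|\le\Xi K^{-1+\de},\label{st1}\\
\Big|\int_{I_K}\|J_tS_tf\|^2dt-d_K(0)\|f\|^2\Big|\le\Xi K^{-1/2}\|f\|^2.\label{st2}
\end{gather}
The fields $W$, $WU$ and $WUU$, with any factors conjugated, are bounded by $\Xi$ in the H\"older--Besov space $C^{-1/2-\de}$. For all $R\in\Pi_NL^2$,
\begin{equation}\label{st3}
|\lan SU-c_NW-\cS U,R\ran|\le\Xi\|R\|_*,\qquad|\lan SR-2\cS R,R\ran|\le\Xi\|R\|_*\|R\|_{H^{3/5}} .
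\end{equation}
\end{lemma}

\begin{proof}
The products in \eqref{st1}, and the matrix elements of the quadratic form in \eqref{st2}, are integrals over $I_K$ of $K^{-2}$ times sums as in Lemma~\ref{l:product}. So their terms with at most one contraction have norms at most $C\ell_K/K$. Let $\nu_t(k)=\EE|W_{t,k}|^2$. The terms with two contractions in $(SP_KU)_q$ and in the integral from \eqref{st2} equal $d_K(q)W_q$ and $\sum_qd_K(q)|f_q|^2$. Indeed, in both cases the two summands of $S$ give the factors $4$ and $2$, and
\[
\int_{I_K}6\,(\dot\nu_t*\nu_t*\nu_t)(q)\,dt=d_K(q).
\]
Now \eqref{st1} and \eqref{st2} follow from Lemma~\ref{l:conv}, since the matrix in \eqref{st2} has size at most $CK^{3/10}$.

Consider the smooth Littlewood--Paley block with frequency $M$ of $W\,P_KU\,P_{K'}U$, where $K'\le K$. By \eqref{basic} its sup-norm is at most $\Xi\max(M,K)^{1/2+\de}(KK')^{-1/2+\de}$. Let $M'=\max(M,K')$. If $K>CM'^4$, we use \eqref{st1} instead and get $\Xi M'^3K^{-1+\de}K'^{-1/2+\de}$. The sum over $K,K'$ is at most $\Xi M^{1/2+\de}$. This is the claim for $WUU$. For $WU$ we replace $P_{K'}U$ by $1$ and put $K'=1$.

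The projection $P_M$ of $SU-c_NW-\cS U$ equals
\[
\sum_{M^{1/10}\le K\le M}P_MSP_KU-c_MP_MW+\sum_{M<K\le N}P_M\big(SP_KU-d_K(0)W\big).
\]
By \eqref{basic} and \eqref{st1}, the $L^2$-norms of these three terms are at most $\Xi M^{19/20+2\de}$, $\Xi M^{1/2+2\de}$ and $\Xi M^{1/2+\de}$. Since $4\de<1/20$, we get the first bound in \eqref{st3}. As $S$ is symmetric, $\lan SR-2\cS R,R\ran$ contains only the terms $\lan SP_MR,P_KR\ran$ with $K^{1/10}\le M\le K$. Each is bounded by $\Xi K^{3\de}M^{-3/5}\|R\|_*\|R\|_{H^{3/5}}$, and these bounds are summable.
\end{proof}

\subsection{The variational formula}
The Bou\'e--Dupuis formula \cite{BD,Us} states that if $F(W)$ and $e^{-F(W)}$ are square integrable, then
\[
-\ln\EE e^{-F(W)}=\inf_v\EE\Big[F(W+Z)+\int\|v_t\|^2dt\Big],\qquad Z=\int J_tv_t\,dt,
\]
where $v$ runs over progressively measurable drifts. We use it for $F=V$ and $F=V-f$. In both cases only the drifts with $\EE\int\|v_t\|^2dt+\EE\|Z\|^4<\infty$ matter, which justifies the martingale identities below. We have
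\begin{align*}
V(W+Z)=V(W)&+2\la\lan B,Z\ran+\la\lan SZ,Z\ran+2\la\lan W,|Z|^2Z\ran\\
&+\tfrac\la2\|Z\|_{L^4}^4+\la^2c_N\big(2\lan W,Z\ran+\|Z\|^2\big).
\end{align*}
Put $v_t=r_t-\la J_tB_t$ and $R=\int J_tr_t\,dt$. Then $Z=R-\la U$ and $W+Z=\Psi+R$. Since $B_t$ is a martingale, $\EE\lan B,Z\ran=\EE\int\lan J_tB_t,v_t\ran dt$. So, up to a constant independent of the drift, $\EE[V(W+Z)+\int\|v_t\|^2dt]$ equals
\[
\cE=\EE\Big[\int\|r_t\|^2dt+\la\lan SR,R\ran-2\la^2\lan SU-c_NW,R\ran+\la^2c_N\|Z\|^2+2\la\mathcal T+\tfrac\la2\|Z\|_{L^4}^4\Big],
\]
where $\mathcal T=\lan W,|Z|^2Z+\la^3|U|^2U\ran$. Therefore
\[
\ln\EE_\rho e^f=\sup_r\big(\EE f(\Psi+R)-\cE\big)+\inf_r\cE,
\]
and it suffices to prove that
\begin{equation}\label{goal}
\cE\ge c\,\EE\|R\|_*^2-C\la,\qquad\inf_r\cE\le C\la .
\end{equation}

\emph{Step 1: completing the square.} By \eqref{st3}, the second and third terms of $\cE$ add up to $2\la\lan\cS Z,R\ran$ plus an error. The vector $\Pi^\flat_KZ$ is determined before the interval $I_K$ starts, and $S_t$ is a martingale. So
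\[
\EE\lan\cS Z,R\ran=\EE\sum_K\int_{I_K}\lan J_tS_t\Pi_K^\flat Z,r_t\ran\,dt .
\]
For $t\in I_K$ set $y_t=r_t+\la J_tS_t\Pi^\flat_KZ$, and denote
\[
x=\|R\|_*,\qquad z=\|Z\|_{L^4},\qquad\mathcal A=\int\|y_t\|^2dt+\tfrac\la2z^4 .
\]
Then $\cE=\EE(\mathcal A+{\rm Err})$. Here ${\rm Err}$ consists of the errors from \eqref{st3}, of $2\la\mathcal T$, and of
\[
\la^2\sum_K\Big(d_K(0)\|Z\|^2-\int_{I_K}\|J_tS_t\Pi_K^\flat Z\|^2dt\Big).
\]

\emph{Step 2: the errors.} By \eqref{st2} the last expression is bounded by $\la^2\Xi\|Z\|^2_{H^{1/4}}$. In $\mathcal T$ the fields $W$, $WU$, $WUU$ are paired with products of three, two and one copies of $R$. By the H\"older inequality applied to increments, these products have $B^{3/5}_{1,\infty}$-norms at most $C\|R\|_{H^{3/5}}(1+\|R\|_{L^4}^2)$. So $|\mathcal T|$ is at most $\Xi$ times this quantity. Now we use that $\|R\|_{L^4}\le z+\Xi$, $\|U\|_{H^{1/4}}\le\Xi$ and $\|R\|_{H^{3/5}}\le x^{2/3}\|R\|^{1/3}$. We get
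\[
|{\rm Err}|\le\la\Xi\big(1+x+x^{5/3}(1+z)^{1/3}+x^{2/3}(1+z)^{7/3}\big).
\]
Since $\frac56+\frac1{12}<1$ and $\frac13+\frac7{12}<1$, for any $\eta>0$ this is at most $\la\eta(x^2+z^4)+\la\Xi$, with $\Xi$ depending on $\eta$. By the definition of $y_t$ and \eqref{basic},
\[
x^2\le C\int\|y_t\|^2dt+\la^2\Xi z^2\le C\mathcal A+\la\Xi .
\]
For small $\eta$ it follows that $|{\rm Err}|\le\frac12\mathcal A+\la\Xi$. This proves the first inequality in \eqref{goal}, and shows that $\cE\le2\,\EE\mathcal A+C\la$.

\emph{Step 3: a trial drift.} We define $r$ on the intervals $I_K$ successively. Put $r_t=-\la J_tS_t\Pi_K^\flat Z$ if $\|\Pi_KS_t\Pi_K\|\le\la^{-1/2}K^{1+\de}$, and $r_t=0$ otherwise. Then $\|R\|_{L^4}\le Cx\le C\la^{1/2}z$. So for small $\la$ we have $z\le2\la\|U\|_{L^4}\le\la\Xi$.

In the first case $y_t=0$. In the second case
\[
\|y_t\|^2\le C\la^2K^{-2}z^2\,\frac{\|\Pi_KS_t\Pi_K\|^4}{\la^{-1}K^{2+2\de}}\le\la\Xi K^{-\de},
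\]
by \eqref{basic} with $\de/4$ in place of $\de$. Hence $\EE\mathcal A\le C\la$, and the second inequality in \eqref{goal} follows.\qed

\end{document}
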